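# Polynomial multiplication over a finite field needs (4 − o(1))n multiplications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that multiplying two polynomials of degree less than $n$ over any fixed finite field $\mathbb F_q$ requires $4n-o(n)$ nonscalar multiplications and divisions. The previous bound in this model was $3n-o(n)$. Without divisions, it was about $3.52n$ for $q=2$ and about $(3+q^{-3})n$ for large $q$. The constant 4 is the best one valid over all finite fields, because the Chudnovsky–Chudnovsky method approaches it as $q\to\infty$. We also determine the complexity asymptotically when $n=q^{c+o(1)}$ for a non-integer $c>0$: it is $(4-2/\lceil c\rceil+o(1))n$. The proof adapts the sparse-witness method that Shpilka used for matrix product.

## 1. Introduction

Let $F=\mathbb F_q$, and let $a=(a_0,\dots,a_{n-1})$ and $b=(b_0,\dots,b_{n-1})$ be indeterminates. We want to compute the coefficients
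$$c_j=\sum_{\mu+\nu=j}a_\mu b_\nu\qquad(0\le j\le 2n-2).$$

A *program of length $r$* is a sequence $\psi_1,\dots,\psi_r\in F(a,b)$ in which $\psi_t=u_tv_t$ or $\psi_t=u_t/v_t$. Here $u_t,v_t$ are $F$-linear combinations of $1$, the inputs and $\psi_1,\dots,\psi_{t-1}$, and divisors are nonzero. The program computes the product if every $c_j$ is an $F$-linear combination of $1$, the inputs and the $\psi_t$.

Let $L_q(n)$ be the least length of such a program. This is the usual nonscalar complexity. Let $R_q(n)$ be the bilinear complexity, or tensor rank, in which every step multiplies a linear form in $a$ by a linear form in $b$. Then $L_q(n)\le R_q(n)$.

### Previous results

If $q\ge 2n-2$, both quantities equal $2n-1$. Kaminski and Bshouty [KB] found the exact rank for $q/2<n-1\le q+1$. For fixed $q$ and $n\to\infty$, the known lower bounds are as follows. See [Po] for a survey and [Wa] for recent work on small $n$.

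| Lower bound | Field | Model | Source |
|---|---|---|---|
| $3.52n$ | $q=2$ | no divisions | Brown–Dobkin 1980 [BD] |
| $3n-o(n)$ | all $q$ | bilinear | Kaminski–Bshouty 1989 [KB] |
| $\left(3+\frac{(q-1)^2}{q^5+(q-1)^3}\right)n-o(n)$ | all $q$ | no divisions | Kaminski 2005 [Ka] |
| $3n-o(n)$ | all $q$ | with divisions | Bshouty–Kaminski 2006 [BK] |

Brown and Dobkin apply the MRRW bound to a binary code of dimension $n$ and distance $n$. The MRRW bound was improved in 2026 (see [AG, Ba]). To reach $4n$ this way, however, one would have to bound the rate at relative distance $1/4$ by $1/4$. The MRRW value there is about $0.354$, and Delsarte's linear program cannot go below $0.27$ [Sa].

The best upper bounds come from interpolation on curves, introduced by Chudnovsky and Chudnovsky [CC]. For square $q\ge9$, the bound for extension fields in [Ra] gives
$$\limsup_{n\to\infty} R_q(n)/n\le 4\left(1+\frac1{\sqrt q-2}\right).$$
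So the limiting constant for large finite fields was known only to lie between 3 and 4. We show that it is 4.

### New results

**Theorem 1.** For every prime power $q$ and all integers $n,d\ge1$,
$$L_q(n)\ \ge\ \Big(4-\frac2d\Big)n-33\,\big(d\,q^{d-1}n^2\big)^{1/3}.$$

Theorem 1 matches known algorithms in two regimes. In the next two theorems, it is the lower bounds that are new.

**Theorem 2.** There are absolute constants $C,q_0$ such that, for all $n\ge2$,
$$L_q(n)\ge 4n-\frac{Cn}{\log_q n}\quad\text{for all }q,\qquad R_q(n)\le 4n+1+\frac{Cn}{\log q}\quad\text{for }q\ge q_0 .$$
In particular, $L_q(n)\ge4n-o(n)$ for every fixed $q$, and no larger constant is valid for all $q$. Both $L_q(n)$ and $R_q(n)$ equal $(4+o(1))n$ whenever $q\to\infty$ and $q=n^{o(1)}$.

**Theorem 3.** Fix $d\ge1$. Let $n\to\infty$, with $q=q(n)$ satisfying $q^{d-1}=o(n)$ and $q^d\ge2n-1$. Then both $L_q(n)$ and $R_q(n)$ equal $(4-2/d+o(1))n$.

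Theorem 2 improves every row of the table. Theorem 3 says that the Chinese remainder algorithm is asymptotically optimal in its range. We do not determine the exact constant for an individual fixed field.

### The method

Shpilka [Sh], building on Bläser [Bl], bounds the complexity of matrix product as follows. Choose a basis among the linear forms attached to the gates, and pass to the dual basis. Find a hard subproblem spanned by very few dual basis vectors. Restricting to it removes almost a whole basis of gates, and the remaining gates must still solve the subproblem. Landsberg [La] later combined such sparse witnesses with the Koszul flattenings of Landsberg and Ottaviani [LO].

In those papers the sparse witness exists because hardness is certified by a polynomial whose degree is far below its number of variables. That argument cannot work here, since over large fields $2n-1$ multiplications suffice. We replace it by two statements.

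* Over a finite field, $o(n)$ dual basis vectors generate all Hankel matrices, apart from $o(n)$ boundary coefficients, if we also allow shifts by $o(n)$ positions (Section 3). As in [KB], finiteness enters through the scarcity of irreducible polynomials of low degree.
* Short shifts barely change the normalized rank of a Koszul flattening. Hence every such generating family needs $2n-o(n)$ multiplications (Section 4).

Thus $2n-o(n)$ gates are removed, and $2n-o(n)$ must remain.

## 2. The dual basis of a program

Let $K$ be the algebraic closure of $F$, and put $N=2n-1$. Let $S=K[x,y]$, and let $S_j$ be the space of forms of degree $j$. Put
$$M_j=(S_{2n-2-j})^*\quad(0\le j\le2n-2),\qquad M_j=0\quad(j>2n-2).$$
Then $M=\bigoplus_{j\ge0}M_j$ is a graded $S$-module under $(ph)(f)=h(pf)$, and $\dim M_0=N$. Multiplication by a nonzero form $p$ is injective on $S$. By duality,
$$pM_j=M_{j+\deg p}.\tag{1}$$
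A subspace of $S_j$, $M_j$ or $M_0^*$ is *defined over $F$* if it has a basis whose monomial coordinates lie in $F$.

To $h\in M_0$ attach the quadratic form
$$Q_h(a,b)=\sum_j h(x^jy^{2n-2-j})\,c_j(a,b).$$
The map $h\mapsto Q_h$ is injective. By a *product* we mean a product of two $K$-linear forms in the $2n$ inputs.

**Proposition 4.** Suppose a program of length $r$ computes all the $c_j$. Then $r\ge N$, and $M_0$ has a basis $h_1,\dots,h_N$ such that:

1. each space $C_i=\operatorname{span}(h_1,\dots,h_i)$ is defined over $F$;
2. for every $J\subseteq\{1,\dots,N\}$, the forms $Q_{h_j}$, $j\in J$, lie in the span of $r-N+|J|$ products.

*Proof.* We use Strassen's elimination of divisions [St], keeping track of the field of definition.

Choose $\xi\in K^{2n}$ at which all the $\psi_t$ are regular and all the divisors are nonzero. Write $f^{(i)}$ for the degree-$i$ part of the Taylor expansion of $f$ at $\xi$. If $\psi=uv$, then
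$$\psi^{(2)}=u^{(1)}v^{(1)}+u^{(0)}v^{(2)}+v^{(0)}u^{(2)}.$$
If $\psi=u/v$, then
$$\psi^{(2)}=\big(-\psi^{(1)}v^{(1)}+u^{(2)}-\psi^{(0)}v^{(2)}\big)/v^{(0)}.$$
By induction there are products $\pi_1,\dots,\pi_r$ with
$$\psi_t^{(2)}\in\pi_t+\operatorname{span}(\pi_1,\dots,\pi_{t-1}).$$

Each $c_j$ is homogeneous quadratic, so $c_j^{(2)}=c_j$. The output coefficients of the program therefore give linear forms $\lambda_t$ on $M_0$, with coefficients in $F$, such that $Q_h=\sum_t\lambda_t(h)\psi_t^{(2)}$. Substituting, we obtain
$$Q_h=\sum_{t=1}^r\gamma_t(h)\pi_t,\qquad \gamma_t\in\lambda_t+\operatorname{span}(\lambda_{t+1},\dots,\lambda_r).\tag{2}$$
Hence $\Gamma_t=\operatorname{span}(\gamma_t,\dots,\gamma_r)$ equals $\operatorname{span}(\lambda_t,\dots,\lambda_r)$ and is defined over $F$. Put $\Gamma_{r+1}=0$.

Since $h\mapsto Q_h$ is injective, $\Gamma_1=M_0^*$. So there are exactly $N$ indices $t_1<\dots<t_N$ with $\Gamma_t\ne\Gamma_{t+1}$. For each $i$, the forms $\gamma_{t_i},\dots,\gamma_{t_N}$ are a basis of $\Gamma_{t_i}$.

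Let $h_1,\dots,h_N$ be dual to $\gamma_{t_1},\dots,\gamma_{t_N}$. For $i<N$, the space $C_i$ is the annihilator of $\Gamma_{t_{i+1}}$, and $C_N=M_0$. This proves the first claim. If $i\notin J$, then $\pi_{t_i}$ has coefficient zero in (2) for every $h=h_j$ with $j\in J$. This proves the second. ∎

## 3. A sparse generating family

Call a family $(h_j)_{j\in J}$ in $M_0$ *$e$-spanning* if
$$\sum_{j\in J}S_eh_j=M_e.$$

**Proposition 5.** Let $d\ge2$. Let $h_1,\dots,h_N$ be a basis of $M_0$ such that every $C_t=\operatorname{span}(h_1,\dots,h_t)$ is defined over $F$. Then some subfamily of at most $N/d$ elements is $e$-spanning, for an integer $e$ with $1\le e\le3dq^{d-1}$.

*Proof.* Put $C_0=0$.

**Selection.** Process $t=1,\dots,N$ in order. Put $t$ into $J$ if there is no nonzero $g\in S_{d-1}$ with
$$gh_t\in\sum_{j\in J,\ j<t}S_{d-1}h_j.$$
Each selected index increases the dimension of $\sum_{j\in J}S_{d-1}h_j$ by $d$. Hence $d|J|\le\dim M_{d-1}\le N$.

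Let $U=\sum_{j\in J}Sh_j$. For every $t\notin J$ we have a nonzero $g_t\in S_{d-1}$ with
$$g_th_t\in U\cap S_{d-1}C_{t-1}.\tag{3}$$

**Relations over $F$.** For $t\notin J$, consider the space
$$\{g\in S_{d-1}:gC_t\subseteq S_{d-1}C_{t-1}\}.$$
It is cut out by linear equations over $F$, and it contains $g_t$. It therefore contains a nonzero form $f_t$ with coefficients in $F$. Thus
$$f_th_t\in S_{d-1}C_{t-1}.\tag{4}$$

Every zero of $f_t$ in $\mathbb P^1(K)$ has degree at most $d-1$ over $F$. So it is a zero of
$$\Delta=\prod_{i=1}^{d-1}\big(x^{q^i}y-xy^{q^i}\big).$$
Factor $g_t=g_t'g_t''$, where every linear factor of $g_t'$ divides $\Delta$, and $g_t''$ is coprime to $\Delta$. Then $g_t'$ divides $\Delta^{d-1}$, and $g_t''$ is coprime to $f_t$.

Let $\delta=\deg g_t''\le d-1$. By coprimality, the part of the ideal $(f_t,g_t'')$ in degree $2d-2$ has dimension $d+(2d-1-\delta)-(d-\delta)=2d-1$. Therefore
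$$S_{2d-2}=S_{d-1}f_t+S_{2d-2-\delta}\,g_t''.\tag{5}$$

**Generation.** Put $U'=U+\sum_{t\notin J}Sg_t''h_t$. By (3), $\Delta^{d-1}U'\subseteq U$.

We show by induction on $t$ that $S_{2d-2}C_t\subseteq U'$. If $t\in J$, then $h_t\in U$ and the step is immediate. If $t\notin J$, then (4) and (5) give
$$S_{2d-2}h_t\subseteq S_{2d-2}C_{t-1}+Sg_t''h_t\subseteq U'.$$

Taking $t=N$ and using (1), we get $M_{2d-2}\subseteq U'$. Put $e=(d-1)(\deg\Delta+2)$. By (1) again,
$$M_e=\Delta^{d-1}M_{2d-2}\subseteq U.$$
So the selected family is $e$-spanning. Finally,
$$\deg\Delta=\sum_{i=1}^{d-1}q^i+(d-1)\le 2(q^{d-1}-1)+q^{d-1},$$
which gives $e\le3(d-1)q^{d-1}$. ∎

## 4. Every generating family is hard

**Proposition 6.** Let $e\ge1$, and let $h_1,\dots,h_k\in M_0$ be $e$-spanning. If $Q_{h_1},\dots,Q_{h_k}$ lie in the span of $\rho$ products, then
$$\rho\ge2n-22\,(en^2)^{1/3}.$$

The bound does not depend on $k$. This matters because the family from Proposition 5 may have order $n/\log n$ members.

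### 4.1 The normalized Koszul rank

In this section we set $y=1$. Let $P_m$ be the space of polynomials in $K[x]$ of degree less than $m$. An element of $M_0$ is then a functional on $P_{2n-1}$, and we extend it arbitrarily to $K[x]$. For a functional $h$ on $K[x]$ and $p\in K[x]$, put $(ph)(f)=h(pf)$. Define the Hankel matrix
$$H_m(h)=\big(h(x^{\mu+\nu})\big)_{0\le\mu,\nu<m}.$$

Let $E$ be the exterior algebra on generators $\varepsilon_1,\dots,\varepsilon_k$, with its monomial basis $(\varepsilon_I)$. Let $\theta_i:E\to E$ be left multiplication by $\varepsilon_i$. For a tuple $\mathbf h=(h_1,\dots,h_k)$ of functionals, define
$$\kappa_m(\mathbf h)=2^{1-k}\operatorname{rank}\sum_{i=1}^k\theta_i\otimes H_m(h_i).$$
The matrix here is the direct sum of the Koszul flattenings of [LO] in all degrees. Clearly $\kappa_m\le2m$, and $\kappa_m$ is nondecreasing in $m$.

**Lemma 7.**

(a) Deleting an entry of $\mathbf h$ does not increase $\kappa_m$. Deleting a zero entry leaves it unchanged.

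(b) If the forms $Q_{h_i}$ lie in the span of $\rho$ products, then $\kappa_n(\mathbf h)\le\rho$.

*Proof.* (a) Write $E=E'\oplus(E'\wedge\varepsilon_i)$, where $E'$ is generated by the other generators. The matrix becomes block triangular. Both diagonal blocks are the matrix of the shorter tuple, and the off-diagonal block vanishes if $h_i=0$.

(b) Write $Q_{h_i}=\sum_{t=1}^\rho\beta_{it}\pi_t$, and pass to the polar forms $Q(z+z')-Q(z)-Q(z')$. In every characteristic this gives
$$\begin{pmatrix}0&H_n(h_i)\\H_n(h_i)&0\end{pmatrix}=\sum_t\beta_{it}W_t,\qquad\operatorname{rank}W_t\le2.$$
Tensor with $\theta_i$ and sum over $i$. The left side then has rank $2^k\kappa_n(\mathbf h)$. The right side becomes $\sum_t\big(\sum_i\beta_{it}\theta_i\big)\otimes W_t$. Exterior multiplication by a vector has rank at most $2^{k-1}$, so the right side has rank at most $2^k\rho$. ∎

### 4.2 Short shifts act almost like scalars

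**Lemma 8.** Let $\mathbf u=(u_1,\dots,u_l)$, where $u_j=\sum_{i=1}^kp_{ji}h_i$ and all $p_{ji}\in K[x]$ have degree at most $e$. Then
$$\kappa_n(\mathbf u)\le\kappa_n(\mathbf h)+4le.$$

*Proof.* Put $D=le$. Since $\kappa_n\le2n$, we may assume $D<n$.

Consider the $(k+l)$-tuples $\tilde{\mathbf h}=(\mathbf h,0,\dots,0)$ and $\tilde{\mathbf u}=(\mathbf h,\mathbf u)$. By Lemma 7(a), it suffices to show that $\kappa_n(\tilde{\mathbf u})\le\kappa_n(\tilde{\mathbf h})+4D$.

Let $E$ now have $k+l$ generators. Extend the natural pairing to a $K[x]$-bilinear map $\langle\cdot,\cdot\rangle:E^*[x]\times E[x]\to K[x]$. For a $(k+l)$-tuple $\mathbf v$ of functionals, define the $K$-bilinear form
$$B_{\mathbf v}(\eta,\omega)=\sum_iv_i\big(\langle\eta,\varepsilon_i\wedge\omega\rangle\big).$$
Its matrix on $(E^*\otimes P_n)\times(E\otimes P_n)$ is $\sum_i\theta_i\otimes H_n(v_i)$.

Let $G$ be the $K[x]$-algebra automorphism of $E[x]$ defined by
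$$G\varepsilon_i=\varepsilon_i+\sum_{j=1}^lp_{ji}\varepsilon_{k+j}\quad(i\le k),\qquad G\varepsilon_{k+j}=\varepsilon_{k+j}.$$
In the expansion of $G\varepsilon_I$, every factor $p_{ji}$ comes with the generator $\varepsilon_{k+j}$. A nonzero term therefore contains at most $l$ such factors. So all matrix entries of $G$ have degree at most $D$.

For all $\eta$ and $\omega$,
$$B_{\tilde{\mathbf u}}(\eta,G\omega)=\sum_{i\le k}h_i\big(\langle\eta,G\varepsilon_i\wedge G\omega\rangle\big)=\sum_{i\le k}h_i\big(\langle\eta,G(\varepsilon_i\wedge\omega)\rangle\big)=B_{\tilde{\mathbf h}}(G^{\mathsf T}\eta,\omega).\tag{6}$$

Put $X=E^*\otimes P_{n-D}$ and $Y=G(E\otimes P_{n-D})$. These are subspaces of $E^*\otimes P_n$ and $E\otimes P_n$ respectively, each of codimension $2^{k+l}D$. Also $G^{\mathsf T}X\subseteq E^*\otimes P_n$. By (6), the rank of $B_{\tilde{\mathbf u}}$ on $X\times Y$ is at most $2^{k+l-1}\kappa_n(\tilde{\mathbf h})$. Restricting a bilinear form lowers its rank by at most the sum of the two codimensions. Hence
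$$2^{k+l-1}\kappa_n(\tilde{\mathbf u})\le2^{k+l-1}\kappa_n(\tilde{\mathbf h})+2\cdot2^{k+l}D.\qquad∎$$

### 4.3 One short tuple of large Koszul rank

In characteristic zero, the invertibility in Step 1 below is due to Landsberg and Ottaviani [LO]. See also [DM] for positive characteristic. We give a direct proof valid over every field.

**Lemma 9.** Let $s,w\ge1$ and $m=sw$. For $0\le j\le2s-2$, let $\varphi_j$ be the functional that extracts the coefficient of $x^{jw+w-1}$. Then
$$\kappa_m(\varphi_0,\dots,\varphi_{2s-2})\ge2m\big(1-s^{-1/2}\big).$$

*Proof.* Put $l=2s-1$, and index the generators of $E$ by $0,\dots,l-1$. Let $E^p$ be the part of $E$ of degree $p$.

For $0\le\mu',\nu'<w$, the equation $(\mu w+\mu')+(\nu w+\nu')=jw+w-1$ holds exactly when $\mu+\nu=j$ and $\mu'+\nu'=w-1$. So the matrix defining $\kappa_m$ is the Kronecker product of a $w\times w$ permutation matrix with the matrix of
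$$\Theta:E\otimes K^s\to E\otimes K^s,\qquad\varepsilon_I\otimes z_\nu\mapsto\sum_{\mu=0}^{s-1}(\varepsilon_{\mu+\nu}\wedge\varepsilon_I)\otimes z_\mu .$$
Here $z_0,\dots,z_{s-1}$ is the standard basis of $K^s$. Write $\Theta_p:E^p\otimes K^s\to E^{p+1}\otimes K^s$ for the graded pieces.

**Step 1: $\Theta_{s-1}$ is invertible.** This matrix is square. Its rows are the pairs $(T,\mu)$ with $|T|=s$, and its columns are the pairs $(I,\nu)$ with $|I|=s-1$. Write
$$T=\{t_0<\dots<t_{s-1}\},\qquad\{0,\dots,l-1\}\setminus I=\{\bar t_0<\dots<\bar t_{s-1}\}.$$
An entry is $\pm1$ if $j=\mu+\nu$ satisfies $j\notin I$ and $T=I\cup\{j\}$. Otherwise it is zero.

Give the rows and columns the integer weights
$$\alpha(T,\mu)=\sum_{i<\mu}t_i-\sum_{t\in T}\binom t2,\qquad\beta(I,\nu)=\sum_{i<\nu}\bar t_i+\sum_{t\in I}\binom t2 .$$
At a nonzero entry,
$$\alpha(T,\mu)+\beta(I,\nu)=\sum_{i<\mu}t_i+\sum_{i<\nu}\bar t_i-\binom j2.\tag{7}$$

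The set $T$ and the complement of $I$ together cover $\{0,\dots,l-1\}$, and they meet only in $j$. The two sums in (7) thus contain $j$ nonnegative integers in all, among which only the value $j$ can be repeated. So (7) is nonnegative, and it vanishes exactly when these integers are $0,\dots,j-1$. That condition is equivalent to $t_\mu=j$, and also to $\bar t_\nu=j$. Call such an entry *tight*.

Each row $(T,\mu)$ has exactly one tight entry, in the column with $I=T\setminus\{t_\mu\}$ and $\nu=t_\mu-\mu\in\{0,\dots,s-1\}$. Each column has at most one tight entry, since $j=\bar t_\nu$ determines the row. The tight entries therefore form a permutation, and the sum of all row and column weights is zero.

For any nonzero term in the expansion of the determinant, the nonnegative quantities (7) then sum to zero. So the term uses only tight entries. Hence the determinant is $\pm1$.

**Step 2: the other degrees.** The map $\Theta$ commutes with right multiplication by elements of $E$.

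Let $p<s-1$. Every nonzero element of $E^p\otimes K^s$ has a nonzero right multiple in degree $s-1$: multiply by a monomial disjoint from one that occurs in it. So $\Theta_p$ is injective by Step 1.

The image of $\Theta$ contains $E^s\otimes K^s$ and all its right multiples. So $\Theta_p$ is surjective for $p\ge s-1$. It follows that
$$\operatorname{rank}\Theta=s\sum_{p\le s-1}\binom lp+s\sum_{p\ge s}\binom l{p+1}=s\Big(2^l-\binom ls\Big).$$
Thus $\kappa_m=2m\big(1-2^{-l}\binom ls\big)$. Finally, $2^{-l}\binom ls=4^{-s}\binom{2s}s\le s^{-1/2}$. ∎

### 4.4 Proof of Proposition 6

We claim that, for every integer $s\ge1$,
$$\rho\ge2n-\frac{2n}{\sqrt s}-10se.\tag{8}$$
If $n<e+s$, the right side is negative. Otherwise put $w=\lfloor(n-e)/s\rfloor\ge1$ and $m=sw$, so that $n-e-s\le m\le n-e$.

Let $\boldsymbol\varphi$ be the tuple of Lemma 9. Since $\mathbf h$ is $e$-spanning, there are polynomials $p_{ji}$ of degree at most $e$ such that $u_j=\sum_ip_{ji}h_i$ agrees with $\varphi_j$ on $P_{2n-1-e}$. This space contains $P_{2m-1}$, so $H_m(u_j)=H_m(\varphi_j)$. Lemmas 7, 8 and 9 now give
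$$\begin{aligned}\rho\ \ge\ \kappa_n(\mathbf h)&\ge\kappa_n(\mathbf u)-4(2s-1)e\\&\ge\kappa_m(\boldsymbol\varphi)-4(2s-1)e\\&\ge2(n-e-s)-\frac{2n}{\sqrt s}-8se+4e.\end{aligned}$$
As $e\ge1$, this implies (8).

If $e>n$, the proposition is trivial. Otherwise take $s=\lceil(n/e)^{2/3}\rceil\le2(n/e)^{2/3}$. The two losses in (8) are then at most $2(en^2)^{1/3}$ and $20(en^2)^{1/3}$. ∎

## 5. Proofs of the theorems

### Theorem 1

Take a program of length $r=L_q(n)$. For $d=1$, the claim follows from $r\ge2n-1$.

Let $d\ge2$, and apply Proposition 5 to the basis from Proposition 4. We obtain an $e$-spanning subfamily indexed by $J$, with $|J|\le N/d$ and $e\le3dq^{d-1}$. Its quadratic forms lie in the span of $r-N+|J|$ products. By Proposition 6,
$$r\ge(2n-1)\Big(1-\frac1d\Big)+2n-22\big(3dq^{d-1}n^2\big)^{1/3}.$$
Since $22\cdot3^{1/3}<32$ and $dq^{d-1}n^2\ge1$, the theorem follows. ∎

### Theorem 2

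For the lower bound take $d=\lceil\frac12\log_qn\rceil$, so that $q^{d-1}\le\sqrt n$. Theorem 1 gives
$$L_q(n)\ge4n-\frac{4n}{\log_qn}-O\big(n^{5/6}(\log n)^{1/3}\big),$$
with an absolute implied constant. The last term is $O(n/\log_2n)$, and hence $O(n/\log_qn)$.

For the upper bound we use the method of [CC] with the following theorem of Elkies, Howe, Kresch, Poonen, Wetherell and Zieve [E+].

> There is an absolute constant $c>0$ such that, for all $q$ and $g$, some smooth projective geometrically irreducible curve of genus $g$ over $\mathbb F_q$ has at least $cg\log q$ rational points.

Let $q$ be large enough that $A=c\log q\ge8$, and put $g=\lceil4N/A\rceil$. The curve then has at least $Ag\ge2N+4g$ rational points. Choose two of them, $P$ and $P'$, and a local parameter $x$ at $P$. Put $D=(N+2g-1)P'$.

By Riemann–Roch, $\dim\mathcal L(D)=N+g$ and $\dim\mathcal L(D-NP)=g$. So expansion at $P$ maps $\mathcal L(D)$ onto $F[x]/(x^N)$. Lift the two input polynomials to $\mathcal L(D)$ by a linear section of this map.

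The product of the lifts lies in $\mathcal L(2D)$. It is determined linearly by its values at any $2\deg D+1=2N+4g-1$ rational points other than $P'$, and each value costs one bilinear multiplication. Its expansion modulo $x^N$ is the required product. Hence
$$R_q(n)\le2N+4g-1\le4n+1+32n/A.\qquad∎$$

### Theorem 3

Since $d$ is fixed and $q^{d-1}=o(n)$, the error term in Theorem 1 is $o(n)$. This gives the lower bound.

The polynomial $x^{q^d}-x$ is squarefree, has degree at least $N$, and has only irreducible factors of degree at most $d$. Choose some of these factors with total degree between $N$ and $N+d-1$. By the Chinese remainder theorem, it suffices to multiply the inputs modulo each chosen factor.

For large $n$ we have $q\ge2d-1$. A factor of degree $\delta\le d$ then costs $2\delta-1\le(2-1/d)\delta$ bilinear multiplications, by evaluation and interpolation. Therefore
$$R_q(n)\le(2-1/d)(N+d-1)\le(4-2/d)n+2d.\qquad∎$$
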